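\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\calclayout

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lm}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Par}[Thm]{}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Not}{Notation}

\newcommand{\G}{\mathbf G}
\newcommand{\B}{\mathbf B}
\newcommand{\T}{\mathbf T}
\newcommand{\U}{\mathbf U}
\newcommand{\W}{\mathbf W}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bD}{\mathbf D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
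\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\dt}{\mathsf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}

\title[Split elements and generic character tables]{Split elements and the existence of generic character tables for finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The finite reductive groups $\G(q)$ of a fixed type are expected to have generic character tables, that is, finitely many formulae in $q$ should give all their character values. We prove this for every connected reductive group, split or twisted, with no assumption on the centre or on the characteristic: there is an integer $m$ such that one generic table serves for all $q$ in a given residue class modulo $m$. The proof has two main steps. Character sheaves have canonical models over cyclotomic fields, and every conjugacy class whose semisimple part has finite order contains an element which is split for all of these models. Secondly, the transition matrix between the resulting characteristic functions and the irreducible characters is constant on residue classes.
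\end{abstract}

\maketitle

\section{Introduction}

Fix a root datum together with a diagram automorphism $\sigma$ of finite order. For each prime power $q$, these data define a connected reductive group $\G$ with a Frobenius map $F$, and hence a finite group $\G(q)=\G^F$. A central aim of the theory is to describe the character tables of all the $\G(q)$ at once. Such generic tables are known for $\mathrm{GL}_n(q)$ by Green \cite{Gr}, and for a number of series of small rank; see \cite{CHEVIE}, \cite{GeMa}. In general, Lusztig's character sheaves \cite{LuCS} provide a basis of the class functions on $\G^F$, and two questions remain.

The first is how the irreducible characters are expressed in this basis. For groups with connected centre, Shoji \cite{Sh} answered it up to roots of unity, whose dependence on $q$ is left open by his theorem. Special linear groups are treated by Bonnaf\'e \cite{Bo} and Shoji \cite{ShSL}, and symplectic and orthogonal groups by Waldspurger \cite{Wa}. For exceptional groups, many of the roots of unity have been found by Geck \cite{Gbad}, \cite{Gexc} and Hetz \cite{H}.

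The second is how to evaluate the basis functions. Here further roots of unity appear, attached to the local systems on unipotent classes, and one looks for ``split'' elements at which they are trivial. This has been done case by case: see Beynon--Spaltenstein \cite{BeSp}, Geck \cite{GGreen}, Hetz \cite{H}, and L\"ubeck--Shoji \cite{LS}, who cover all groups apart from one class in type $\dt E_7$. The answer can depend on $q$ in an unexpected way; for one class in type $\dt E_8$, it involves $q$ modulo $3$.

There are general results which compare different powers of a fixed prime; see \cite{Gbad}, \cite{GGreen}, \cite{Glau}. To our knowledge, however, the existence of generic character tables has not been established in general, for instance for the spin groups. A priori, the unknown constants might involve Jacobi sums, or the cubic residue symbol of $2$, and then no congruence condition on $q$ would determine them. We prove that this never happens. Our main result, Theorem~\ref{Main}, states that \emph{for every root datum and every $\sigma$ there is an integer $m$ such that the groups $\G(q)$, with $q$ in a fixed class modulo $m$, share a generic character table}. It concerns all irreducible characters at all elements.

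Our starting point is the observation of Hetz \cite{H} that in type $\dt E_8$ nearly all the roots of unity become $1$ at once if unipotent elements are chosen in suitable Bruhat cells. We prove a statement of this kind for all groups, all character sheaves and non-unipotent classes as well (Theorem~\ref{Split}). The cells come from Lusztig's work on elliptic elements \cite{LuWeylUni}, \cite{LuEllip}. We work over $\Q$, so that different characteristics can be compared through Frobenius elements in a single Galois group. The irreducible characters are then recovered from the convolution of character sheaves (Theorem~\ref{Const}). This step does not use the conjectural relation between character sheaves and almost characters.

The plan of the paper is the following. Section~\ref{SecMain} defines generic tables and states the main result. In Section~\ref{SecBruhat} we locate the distinguished classes in Bruhat cells. The canonical models of character sheaves are constructed in Section~\ref{SecTate}, and the split elements in Section~\ref{SecSplit}. Section~\ref{SecIrr} deals with the irreducible characters, and the table is assembled in Section~\ref{SecTable}.

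\begin{Not}
We write $\G$ for the split reductive group over $\Z$ with the given root datum, and also for its base changes. Let $\B=\T\U$ be a Borel subgroup, $X$ and $Y$ the character and cocharacter lattices of $\T$, and $X_\Q=X\otimes\Q$, $Y_\Q=Y\otimes\Q$. The Frobenius map acts on $Y$ as $q\sigma$. Let $\W$ be the Weyl group, $l$ its length function, and $\dot w\in N_\G(\T)(\Z)$ a representative of $w\in\W$. For a standard Levi subgroup $\bL$ we put $\bD_\bL=\bL/[\bL,\bL]$. We use $\Ql$-sheaves, with $\ell$ invertible in the ground field, and fix an isomorphism $\Ql\cong\mathbb C$. By \cite{Luclean}, the results of \cite{LuCS} and \cite{LuGreen} need no restriction on the characteristic; the geometric ones carry over to characteristic $0$ by reduction modulo large primes.
\end{Not}

\section{Generic character tables}\label{SecMain}

In this section, we make the notion of a generic table precise and formulate the main result. The definition follows the shape of the tables in \cite{CHEVIE}. By a \emph{domain} in $Y_\Q$ we mean a set obtained from an affine subspace by removing finitely many sets $E+Y$, with $E$ an affine subspace. Domains in $X_\Q$ are defined likewise.

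\begin{Def}\label{Table}
A \emph{generic table} consists of an integer $n\geqslant1$ and the following data.
\begin{enumerate}[label=(\alph*)]
\item A finite set $I$ of class types and, for $i\in I$, a domain $Z_i\subseteq Y_\Q$ and elements $w_i\in\W$, $c_i\in Y$.
\item A finite set $J$ of character types and, for $j\in J$, a domain $\Theta_j\subseteq X_\Q$ and elements $w_j\in\W$, $d_j\in X_\Q$.
\item Laurent polynomials $f_{i,j,x}\in\mathbb C[v,v^{-1}]$, for $i\in I$, $j\in J$, $x\in\W$.
\end{enumerate}
Its \emph{specialisation at $q$} is the matrix with columns $(i,t)$ and rows $(j,\theta)$, where
\[t\in Z_i,\quad(qw_i\sigma-1)t\in c_i+nY,\qquad\theta\in\Theta_j,\quad\theta\circ(qw_j\sigma-1)\in d_j+X,\]
and with entries
\begin{equation}\label{Entry}
\sum_{x\in\W}f_{i,j,x}(\sqrt q)\,\exp\bigl(2\pi\mathrm i\,\langle\theta,(qw_j\sigma-1)x(t)\rangle\bigr).\tag{$\spadesuit$}
\end{equation}
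\end{Def}

\begin{Thm}\label{Main}
There is an integer $m\geqslant1$, depending only on the root datum and on $\sigma$, with the following property. For each residue class $a$ modulo $m$ there is a generic table whose specialisation at any prime power $q\equiv a\bmod m$ is, after deleting repeated rows and columns, the character table of $\G(q)$.
\end{Thm}

The proof occupies Sections \ref{SecBruhat}--\ref{SecTable}.

\begin{Rem}
(a) The parameters have their usual meaning. The class $(i,t)$ has semisimple part $t\bmod Y$, and the character $(j,\theta)$ lies in the Lusztig series of $\lambda_j+\theta$, where $\lambda_j\in X_\Q/X$ depends only on $j$.

(b) Theorem~\ref{Main} is an existence statement. We do not compute the $f_{i,j,x}$ or a value of $m$. The Suzuki and Ree groups are not considered.
\end{Rem}

\section{Distinguished classes and Bruhat cells}\label{SecBruhat}

In this section, $\G$ is semisimple over an algebraically closed field $k$ of characteristic $p\geqslant0$. We call $g\in\G$ \emph{distinguished} if $C_\G^\circ(g)$ is unipotent.

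\begin{Par}{\bf Two varieties.}\label{Var}
For $w\in\W$, let
\[\fB_w=\{(g,x\B)\mid x^{-1}gx\in\B w\B\},\qquad\tilde\fB_w=\{(g,x\U)\mid x^{-1}gx\in\U\dot w\U\},\]
and let $\G_w$ be the image of $\fB_w$ in $\G$. If $w$ has minimal length in its conjugacy class, then $\G_w$ depends only on that class \cite[0.2]{LuWeylUni}. If $w$ is elliptic, that is, has no non-zero fixed vector in $Y_\Q$, then $\tilde\fB_w\to\fB_w$ is a pull-back of the isogeny $t\mapsto w^{-1}(t)t^{-1}$ of $\T$, locally on $\G/\B$.
\end{Par}

The next lemma is in essence due to Lusztig \cite[\S5]{LuWeylUni}. We give the argument because we need it for all $p$.

\begin{Lm}\label{Ell}
Every elliptic class of $\W$ contains an element $w$ of minimal length with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The stabiliser in $\G$ of a point $(g,\B')\in\fB_w$ lies in a maximal torus of $\B'$. In particular, $\G$ acts on $\tilde\fB_w$ with trivial stabilisers.
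\item The map $\fB_w\to\G$ is smooth of relative dimension $l(w)$, so $\G_w$ is open.
\end{enumerate}
\end{Lm}

\begin{proof}
By Geck--Michel \cite{GeMi}, we can choose $w$ such that, in the positive braid monoid, a power of $w$ is divisible by the longest element. Call a set of Borel subgroups convex if it contains every minimal gallery between two of its members. A convex set containing all $g^i\B'g^{-i}$ contains a gallery whose type is that power of $w$. A braid relation replaces a minimal subgallery by another with the same ends, so the set contains two opposite Borel subgroups.

The Borel subgroups containing a given element of the stabiliser form such a set, which gives (a). The variety $\fB_w$ is smooth of dimension $\dim\G+l(w)$. A linear form $\xi$ on $\mathrm{Lie}\,\G$ which kills the image of the differential at $(g,\B')$ is fixed by $g$ and vanishes on $\mathrm{Lie}\,\B'$. The Borel subgroups on whose Lie algebra $\xi$ vanishes form a convex set. Hence $\xi=0$, which gives (b).
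\end{proof}

\begin{Prop}\label{Dist}
If $g\in\G$ is distinguished, there is an element $w$ as in Lemma~\ref{Ell} such that $g\in\G_w$ and $l(w)=\dim C_\G(g)$.
\end{Prop}

This is a case of Lusztig's description of strata in \cite[\S5]{LuStrata}. We deduce it from his results on unipotent classes.

\begin{proof}
We may assume that $\G$ is almost simple, and change it by central isogenies. Let $g=su$ be the Jordan decomposition. Then $\bH=C_\G^\circ(s)$ is semisimple and $u$ is distinguished in $\bH$.

(a) Suppose that $s$ is central. This always holds in type $\dt A$, and in types $\dt B$, $\dt C$, $\dt D$ if $p=2$. Lusztig's map from the classes of $\W$ to the unipotent classes is surjective, and it sends a non-elliptic class to a class which meets a proper Levi subgroup. It sends the class of an elliptic element $w$ of minimal length to a class in $\G_w$ with centraliser dimension $l(w)$. For all this see \cite[\S4]{LuWeylUni}, \cite{LuEllip}, \cite{LX}. The assertion follows.

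(b) Let $\G$ be $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$, with $p\neq2$. Then $V$ is an orthogonal sum of Jordan blocks of $g$ with eigenvalues $\pm1$. For each eigenvalue the sizes are distinct; they are even in the symplectic case and odd in the orthogonal case. Allowing $\det g=-1$, we prove the following by induction on $\dim V$. There is a complete isotropic flag whose position relative to its $g$-translate is a signed permutation $w$ having only negative cycles, of lengths $r_1\geqslant r_2\geqslant\cdots$, such that $2r_1$ is at most the degree of the minimal polynomial of $g$ and
\[\dim C_\G(g)=l(w)=\sum_i(2i-1)r_i-\delta.\]
Here $\delta$ is the number of cycles if $V$ is orthogonal of even dimension, and $0$ otherwise. For $w\in\W$, the right hand side is the minimal length in the class of $w$ \cite[\S3.4]{GePf}.

If $g$ has a single eigenvalue, use (a) for $\pm g$; by \cite[4.2]{LuWeylUni} the largest Jordan block then has size $2r_1$ or $2r_1+1$. Otherwise write $V=V_1\perp V_2$, where $V_1$ is the sum of the largest blocks for the two eigenvalues. It has even dimension $2r_1$, and up to isometry it is determined by the characteristic polynomial $f$ of $g|_{V_1}$. So we may take $V_1=k[x]/(f)$ with $(x^i,x^j)=\epsilon(x^{j-i})$, where $\epsilon$ is the linear form with $\epsilon(x^j)=0$ for $|j|<r_1$ and $\epsilon(x^{r_1})=1$. Indeed, this bilinear form is non-degenerate, alternating if $f(0)=1$ and symmetric if $f(0)=-1$.

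The flag spanned by $1,x,\ldots,x^{r_1-1}$ has relative position $w_1\colon e_1\mapsto\cdots\mapsto e_{r_1}\mapsto-e_1$. The length of $w_1$ is $r_1$ in the symplectic and $r_1-1$ in the orthogonal case, and this is the centraliser dimension of $g|_{V_1}$. Continue the flag with the one given by induction in $V_2$, of position $w_2$. Counting roots gives $l(w_1\times w_2)=l(w_1)+\dim V_2+l(w_2)$. The centraliser dimension obeys the same recursion, because $\dim\Hom_{k[g]}(V_1,V_2)=\dim V_2$, and so does the displayed sum.

(c) Let $\G$ be exceptional and $s$ non-central. The prime $p$ can be bad for a factor of $\bH$ only for $\dt E_6$ with $p=2$ and $\dt E_7$ with $p=3$. In all cases, therefore, $u$ is a Richardson element of a distinguished parabolic subgroup of $\bH$; see \cite{LieSei}. Let $\bM$ be its Levi complement. The factors of $\bH$ not of type $\dt A$, and the possibilities for $\bM$ other than a torus, are as follows (see \cite[\S5.9]{C}).
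\[\begin{array}{lll}
\G&\text{factor of }\bH&\bM\\ \hline
\dt F_4&\dt B_4,\ \dt C_3&\tilde{\dt A}_1,\ \dt A_1+\tilde{\dt A}_1\\
\dt E_7&\dt D_6&\dt A_1,\ 2\dt A_1\\
\dt E_8&\dt D_5,\ \dt D_8,\ \dt E_6,\ \dt E_7&\dt A_1,\ 2\dt A_1,\ 3\dt A_1,\ \dt A_2+2\dt A_1,\ \dt A_2+3\dt A_1,\ 2\dt A_2+\dt A_1
\end{array}\]
Each subsystem in the last column is unique up to $\W$-conjugacy and belongs to a distinguished parabolic subgroup of $\G$. Thus $\bM$ is always a Levi complement of a distinguished parabolic subgroup $\bP=\bM\U_\bP$ of $\G$. We have $\dim C_\G(g)=\dim\bM$. The class of $g$ meets $s\U_\bP$ in a dense subset, since a Richardson class depends only on the Levi complement \cite{LuSp}.

Let $w$ be attached by (a) to the Richardson class of $\bP$ in some large characteristic, so that $l(w)=\dim\bM$. As $\G_w$ is open, it is enough to show that it meets $s\U_\bP$. For this we may take $k=\overline\F_p$ and a split Frobenius map fixing $s$. By Ree's formula (see \cite[1.2]{LuWeylUni}), the number of rational points of $\fB_w$ over $s\U_\bP$ is
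\[|\U_\bP^F|\sum_{\phi\in\Irr(\W)}\phi_q(T_w)\dim[\phi]^{\U_\bP^F}.\]
Here $\phi_q$ and $[\phi]$ are the Hecke algebra character and the principal series representation labelled by $\phi$; we have used that $s$ acts trivially on $[\phi]^{\U_\bP^F}$. This number is a polynomial in $\sqrt q$ which depends neither on $p$ nor on $s$. It is non-zero, as we see by taking $s=1$ and $p$ large.
\end{proof}

\section{Character sheaves over cyclotomic fields}\label{SecTate}

From now on $\G$ is reductive, and $k_0$ is either $\Q$ or $\F_p$. In this section, we single out a rational structure on each character sheaf. Over a finite field, the normalisation is closely related to the one in \cite[\S14]{LuCS}. We construct it with the horocycle transform of Mirkovi\'c--Vilonen \cite{MV}.

\begin{Par}{\bf Tate modules.}\label{Conv}
The letter $K$ always denotes a field $k_0(\mu_m)$, with $m$ invertible in $k_0$. Let $\Gamma_K\subseteq\Gamma$ be the absolute Galois groups of $K$ and $k_0$, and let $\kappa$ be the character of $\Gamma$ on $\Ql(-1)$. A finite-dimensional $\Gamma_K$-module is called \emph{Tate} if its composition factors are integral powers of $\kappa$. The image of $\Gamma_K$ then has connected and solvable Zariski closure. In particular, a Tate module with finite image is trivial.

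All complexes are defined over some $K$, while $\Hom$ and cohomology are taken geometrically and viewed as $\Gamma_K$-modules. \emph{An assertion about given complexes is understood to hold once $m$ is sufficiently divisible.}

We identify the roots of unity in $\overline k_0$ with a subgroup of $\Q/\Z$. The torsion points of $\T$ are then elements of $Y_\Q/Y$. Each $\lambda\in X_\Q/X$ of order invertible in $k_0$ defines a Kummer local system $\cL_\lambda$ on $\T$, trivialised at $1$. Its cohomology and its stalks at torsion points are Tate.
\end{Par}

\begin{Lm}\label{Model}
Let $M$, $M'$ be geometrically semisimple perverse sheaves over $K$ such that $\Hom(M,M')$ is Tate. Let $P$ be a simple geometric constituent of both. Then $P$ has a model over $K$ for which the $P$-isotypic part of $M$ is a direct summand $P\otimes V$, with $V$ a Tate module.
\end{Lm}

\begin{proof}
The group $\Gamma_K$ permutes the isotypic summands $\Hom(V,V')$ of $\Hom(M,M')$. Since its Zariski closure is connected, it fixes each of them. Since that closure is solvable, the projective action on $V$ fixes a line. This line defines a model $P\subseteq M$. Now $V'=\Hom(P,M')$ is a non-zero quotient of $\Hom(M,M')$, so it is Tate. As $V^*\otimes V'$ is Tate, so is $V$.
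\end{proof}

\begin{Par}{\bf The horocycle transform.}\label{Horo}
We write $*$ for convolution with compact supports on $\G$, and $\delta_S$ for the constant sheaf on $S\subseteq\G$, extended by zero. Let $\cH$ be the class of $\U\times\U$-equivariant complexes on $\G$ whose cohomology sheaves on each $\dot w\T$ are iterated extensions of Tate twists of Kummer local systems.

This class is stable under convolution, and under convolution with the $\delta_{\U\dot y\U}$ for $y\in\W$. To see this, it suffices to convolve a Kummer local system on a cell $\B w\B$ with one on $\B$, or with $\delta_{\U\dot s\U}$ for a simple reflection $s=s_\alpha$. In the first case, and in the second if $sw>w$, the result is a Kummer local system on a cell, tensored with Tate modules. If $sw<w$, use that $\delta_{\U\dot s\U}*\delta_{\U\dot s\U}$ is an extension of $\delta_{\U\dot s^2\U}$ and $\delta_{\U\dot s\U}*\alpha^\vee_!\Ql$, up to shifts and twists.

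For $M$ equivariant under conjugation by $\B$, let $\ch(M)$ be the direct image under $\G\times_\B\G\to\G$ of the complex induced by $M$. Let $M\in\cH$, and let $A$ be equivariant under conjugation by $\G$. Then $A*\ch(M)=\ch(A*M)$. Decomposing $\G/\B$ into Bruhat cells, we also find that, up to shifts and twists,
\begin{enumerate}[label=(\roman*)]
\item $\delta_\U*\ch(M)$ is an iterated extension of the $\delta_{\U\dot y\U}*M*\delta_{\U\dot y^{-1}\U}$, so it lies in $\cH$;
\item $R\Gamma_c(\G,A\otimes\ch(M))$ is an iterated extension of copies of $R\Gamma_c(\G,(\delta_\U*A)\otimes M)$.
\end{enumerate}

The set $\hat\G_\lambda$ of character sheaves attached to $\cL_\lambda$ consists of the geometric constituents of the complexes $\overline K$ of \cite[2.8--2.10]{LuCS}. Each $\overline K$ has the form $\ch(M)$, where $M\in\cH$ is a convolution over $\B$ of sheaves on minimal parabolic subgroups. It is pure, and its Verdier dual is of the same kind up to shift and twist. By relative hard Lefschetz \cite[5.4]{BBD}, it is over $K$ the direct sum of its shifted perverse cohomology sheaves. The formula for $A*\ch(M)$ and \cite[2.9]{LuCS} show:
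\begin{enumerate}[label=(\roman*),start=3]
\item if $A'\in\hat\G_\lambda$, then all geometric perverse constituents of $A*A'$ lie in $\hat\G_\lambda$.
\end{enumerate}
\end{Par}

\begin{Def}
A conjugation-equivariant complex $A$ on $\G$ is \emph{of Tate type} if its geometric perverse constituents are character sheaves and $\delta_\U*A\in\cH$.
\end{Def}

This property passes to cones and direct summands, and from $A\otimes V$ to $A$ if $V\neq0$ is a Tate module. By \ref{Horo}(i) it holds for $\ch(M)$ whenever $M\in\cH$.

\begin{Prop}\label{Can}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Every character sheaf has a model of Tate type. It is pure, and unique up to Tate twist. We call such a model \emph{canonical}.
\item If $A$ is canonical and $A'$ is of Tate type, then $H_c^i(\G,A\otimes A')$ and $\Hom(A',A[i])$ are Tate for all $i$.
\item The perverse composition factors of a complex of Tate type are canonical.
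\item Tate type is preserved by convolution, parabolic induction and restriction, restriction to $[\G,\G]$, translation by central torsion points, tensoring with Kummer local systems on $\bD_\G$, the action of $\Gamma$, and automorphisms of $(\G,\T)$ over $\Z$.
\end{enumerate}
\end{Prop}

\begin{proof}
By \ref{Horo}(ii) and duality, (b) holds with any $\overline K$ in place of $A$. In particular $\End(\overline K)$ is Tate. Apply Lemma~\ref{Model} with $M=M'$ a perverse cohomology sheaf of $\overline K$. We obtain a model $A$ of any given constituent such that a shift of $A\otimes V$ is a summand of $\overline K$, with $V\neq0$ Tate. So $A$ is pure and of Tate type, and it satisfies (b). Any other model is the twist of $A$ by a character of $\Gamma_K$. If it is of Tate type, that character is a power of $\kappa$ by (b). This proves (a) and (b).

For (c), let ${}^pH^i(A')$ be the top perverse cohomology sheaf of $A'$, and let $A$ be a canonical model of one of its simple geometric quotients. By (b), we may twist $A$ so that $\Hom({}^pH^i(A'),A)$ has a non-zero invariant vector. This gives a morphism $A'\to A[-i]$ over $K$. Its cone is of Tate type and has fewer constituents, and we conclude by induction.

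In (d), the case of convolution holds because $(\delta_\U*A)*(\delta_\U*A')$ is a shifted twist of $\delta_\U*A*A'$. For induction, (c) and the proof of (a) reduce us to the complexes $\ch(M)$ on a Levi subgroup, which induce to complexes of the same form. The remaining operations commute with $\delta_\U*{}$ and preserve $\cH$; for an automorphism we first compose with some $\mathrm{ad}(\dot w)$ so that it fixes $\B$. That the constituents remain character sheaves is \ref{Horo}(iii) for convolution, \cite[4.8, 6.9]{LuCS} for induction and restriction, and clear otherwise.
\end{proof}

\section{Split elements}\label{SecSplit}

The aim of this section is the following result.

\begin{Thm}\label{Split}
Let $\Sigma$ be a conjugacy class of $\G(\overline k_0)$ whose semisimple parts have finite order. Then there is a point $g\in\Sigma(K)$, for some $K=k_0(\mu_m)$, such that the stalks at $g$ of every complex of Tate type are Tate modules.
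\end{Thm}

We call such a point \emph{split}. For the complex induced from the constant sheaf on $\T$, the condition implies that $\Gamma_K$ fixes the irreducible components of the Springer fibre of $g$, as in the definition of Beynon--Spaltenstein \cite{BeSp}.

\begin{Par}{\bf Steinberg fibres.}\label{Stein}
Let $s\in\T$ be a torsion point, and let $\cS$ be the variety of all elements whose semisimple part is conjugate to $s$. It is a finite union of conjugacy classes. We use two standard consequences of the generalised Springer correspondence for $C^\circ_\G(s)$; see \cite[\S6]{LuIC} and \cite[\S8, 23.1]{LuCS}. The restriction of a character sheaf to $\cS$ is a shift of a geometrically semisimple perverse sheaf. Every simple $\G$-equivariant perverse sheaf on $\cS$ occurs in such a restriction.
\end{Par}

\begin{Lm}\label{Local}
If $A$ and $A'$ are of Tate type, then $H_c^*(\cS,A\otimes A')$ is Tate.
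\end{Lm}

\begin{proof}
We use induction on the semisimple rank, and may assume that $A$ is canonical. If $A$ is not cuspidal, Proposition~\ref{Can} allows us to replace it by $\ind_\bL^\G A_0$, with $A_0$ canonical on a proper Levi subgroup. Then $R\Gamma_c(\cS,\ind_\bL^\G A_0\otimes A')$ is an iterated extension of shifted twists of $R\Gamma_c(\cS\cap\bL,A_0\otimes\res_\bL^\G A')$. As $\cS\cap\bL$ is a finite union of Steinberg fibres of $\bL$, the induction hypothesis applies.

Let $A$ be cuspidal. Let $\pi\colon\G\to\bD_\G$ be the projection and $N=\pi_!(A\otimes A')$. Character sheaves are equivariant under translation by a power of the connected centre \cite[2.18]{LuCS}, and we may take $A'$ canonical. So the pull-back of $N$ under a suitable power map $[e]$ of $\bD_\G$ has geometrically constant cohomology sheaves. Since $[e]_*\Ql$ is a sum of Kummer local systems, $H_c^*(\bD_\G,[e]^*N)$ is Tate by Proposition~\ref{Can}(b),(d). Its top group is a twist of the fibre of the top cohomology sheaf of $[e]^*N$, so that fibre is Tate. Truncating and repeating, we see that the stalks of $N$ at torsion points are Tate.

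Finally, the support of $A$ meets the fibre of $\pi$ through $s$ in finitely many Steinberg fibres. Hence $H_c^*(\cS,A\otimes A')$ is a direct summand of the stalk of $N$ at $\pi(s)$.
\end{proof}

\begin{Prop}\label{Rigid}
The irreducible $\G$-equivariant local systems on a class $\Sigma\subseteq\cS$ have models $\cE$ with the following property. For every $A$ of Tate type, each cohomology sheaf of $A|_\Sigma$ has the form $\bigoplus_\cE\cE\otimes V_\cE$, where the $V_\cE$ are Tate.
\end{Prop}

\begin{proof}
Let $\cT$ be the smallest class of equivariant complexes on $\cS$ which contains the restrictions of complexes of Tate type and is closed under shifts, twists, cones, summands, and cancellation of a non-zero Tate tensor factor. By Lemma~\ref{Local}, $H_c^*(\cS,M\otimes M')$ is Tate for all $M,M'\in\cT$. Dually, $\Hom(M,\mathbb DM')$ is Tate. By \ref{Stein} and Lemma~\ref{Model}, every simple equivariant perverse sheaf on $\cS$ therefore has a model in $\cT$. This defines the models $\cE$. We write $\cE_!$ for the extension by zero.

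Suppose that $\cE_!\in\cT$ for all $\cE$ on a class $\Sigma$. Let $M\in\cT$, and let $\bigoplus\cE\otimes V_\cE$ be the top cohomology sheaf of $M|_\Sigma$. Let $\cE'$ be the chosen model of the dual of $\cE$. In the highest possible degree, $H_c^*(\Sigma,M\otimes\cE')$ is the tensor product of $V_\cE$ with the line $H_c^{2\dim\Sigma}(\Sigma,\cE\otimes\cE')$. Both the product and the line are Tate, so $V_\cE$ is Tate. After truncation the pairings with all $\cE'$ are still Tate, and we can repeat the argument. Thus all cohomology sheaves of $M|_\Sigma$ have the required form. In particular, $M|_\Sigma$ extended by zero lies in $\cT$.

It remains to show that $\cE_!\in\cT$ always holds. We use induction on $\dim\Sigma$. Apply the previous paragraph to the intersection cohomology complex of $\cE$ and the classes in the boundary of $\Sigma$. That complex and its restriction to the boundary then lie in $\cT$, and hence so does $\cE_!$.
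\end{proof}

\begin{Par}{\bf Proof of Theorem~\ref{Split} for distinguished classes.}\label{ProofDist}
Let $\G$ be semisimple and $\Sigma$ distinguished, and take $w$ as in Proposition~\ref{Dist}. Let $A_w$ be the direct image with compact supports of $\Ql$ under $\tilde\fB_w\to\G$. By \ref{Var}, it is a sum of complexes $\ch(M)$ with $M$ a Kummer local system on $\B w\B$. So $A_w$ is of Tate type.

By Lemma~\ref{Ell}, the fibre of $\tilde\fB_w$ over $g\in\Sigma$ has pure dimension $l(w)=\dim C_\G(g)$, and $C_\G(g)$ acts freely on it. Its irreducible components are therefore the $C_\G^\circ(g)$-orbits. They form a non-empty set on which $A_\G(g)=C_\G(g)/C_\G^\circ(g)$ acts freely. As $g$ varies, they form a finite \'etale covering $\Sigma'\to\Sigma$, defined over $K$. Let $\cR$ be the direct image of $\Ql$ under this covering. It is a Tate twist of the top cohomology sheaf of $A_w|_\Sigma$. By Proposition~\ref{Rigid},
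\[\cR=\bigoplus_\cE\cE\otimes V_\cE\]
with $V_\cE$ Tate, and every $V_\cE$ is non-zero because the action of $A_\G(g)$ is free.

Hence $\End(\cR)$ is Tate. As $\Gamma_K$ acts on it through a finite group, it acts trivially. So the geometric components of $\Sigma'$ and all geometric automorphisms of the covering are defined over $K$. A component is a homogeneous space under $\G$. The union of the fields $k_0(\mu_m)$ has dimension at most $1$, so after enlarging $K$ this space has a rational point \cite[II.3.3, III.2.4]{Se}. Let $g\in\Sigma(K)$ be its image. The automorphisms of the covering are transitive on the fibre over $g$, so this whole fibre is rational. Thus $\Gamma_K$ acts trivially on $\cR_g$, and every $\cE_g$ is Tate. By Proposition~\ref{Rigid}, $g$ is split.
\end{Par}

\begin{Par}{\bf Proof of Theorem~\ref{Split} in general.}
Take $g\in\Sigma$, and let $\bL$ be the centraliser of a maximal torus of $C_\G^\circ(g)$. We may assume that $\bL$ is the standard Levi complement of a standard parabolic subgroup $\bP$. Then $g$ is the product of a central torsion point of $\bL$ and a distinguished element of $[\bL,\bL]$. By \ref{ProofDist} and Proposition~\ref{Can}(d), we can choose $g$ to be split in $\bL$.

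Let $A$ be canonical on $\G$. Then $H_c^*(g\U_\bP,A)$ is Tate, being the stalk of $\res_\bL^\G A$ at $g$ up to a twist. A suitable central cocharacter of $\bL$ acts on $g\U_\bP$ with the single fixed point $g$. By localisation, restriction to $g$ is an isomorphism on $\mathbb G_m$-equivariant cohomology with compact supports in large degrees. So $H^i_{\mathbb G_m}(\{g\},A)$ is Tate for large $i$. The cohomology sheaves of $A$ lie in degrees of one parity \cite[24.11]{LuCS}. Therefore the spectral sequence
\[H^*(B\mathbb G_m)\otimes H^*(A_g)\Longrightarrow H^*_{\mathbb G_m}(\{g\},A)\]
degenerates, and $H^*(A_g)$ is Tate. Proposition~\ref{Can}(c) completes the proof.\qed
\end{Par}

\begin{Rem}
Lemma~\ref{Ell} also accounts for the exceptional sign of Beynon--Spaltenstein. Let $u_0$ lie in the class $\dt D_8(a_3)$ of $\dt E_8(q)$, where $p\neq3$ and $F$ acts trivially on $A_\G(u_0)\cong\mathfrak S_3$. Let $\varepsilon$ be the sign character and $\delta$ the sign attached to it in the Green functions. By \cite[\S4, \S6]{H}, the fibre of $\fB_w$ over the twist of $u_0$ by $b\in\mathfrak S_3$ has $q^{28}(1+\delta\varepsilon(b))$ rational points. So the stabiliser of a point of this fibre has order $3$. Choose $b$ with $\varepsilon(b)=\delta$, and a rational point $(u,\B')$. Its stabiliser embeds in the split torus $\B'/R_u(\B')$, so $F$ acts on it by the $q$th power. It also acts by conjugation with $b$. Hence $\delta=\varepsilon(b)\equiv q\bmod3$, as found in \cite{BeSp} and \cite{GGreen}.
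\end{Rem}

\section{Irreducible characters and characteristic functions}\label{SecIrr}

In this section, we pass to the finite groups. In order to include twisted Levi subgroups, we allow $\sigma$ to be any automorphism of $(\G,\T)$ over $\Z$ of finite order.

\begin{Par}{\bf Frobenius elements.}\label{Frob}
Fix $n\geqslant1$, invertible in $k_0$. Choose canonical models of the character sheaves in $\hat\bL_\lambda$, for all standard Levi subgroups $\bL$ and all $\lambda$ with $n\lambda=0$. Here and in Section~\ref{SecTable}, only finitely many complexes and split elements over $\overline k_0$ will be used. We fix a multiple $m$ of $n$ such that the results above hold for all of them over $K=k_0(\mu_m)$.

If $k_0=\F_p$, let $q$ run through the powers of $p$. If $k_0=\Q$, let $q$ run through the powers of all sufficiently large primes $p$, and choose a place of $\overline\Q$ above $p$. Our finitely many varieties, complexes and morphisms then have good reduction at this place, compatibly with the operations applied to them \cite[\S6.1]{BBD}. In particular, the chosen sheaves reduce bijectively to the character sheaves of the same series in characteristic $p$.

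In both cases, a \emph{Frobenius element for $q$} is an element $\gamma\in\Gamma$ which induces the inverse of the $q$th power map on $\overline\F_p$. We have $\kappa(\gamma)=q$. From now on $q$ lies in a fixed class $a$ modulo $m$ which contains infinitely many such $q$. All Frobenius elements then lie in one coset $\gamma_1\Gamma_K$.
\end{Par}

\begin{Lm}\label{Poly}
Let $V$ be a Tate module, and let $\varphi\in\mathrm{GL}(V)$ be such that $\varphi h\varphi^{-1}$ acts as $\gamma_1h\gamma_1^{-1}$ for all $h$ in an open subgroup of $\Gamma_K$. Then there is a Laurent polynomial $f$ with $\tr(\varphi h,V)=f(q)$ whenever $\gamma_1h$ is a Frobenius element for $q$. If some power $\varphi^e$ acts as $\gamma_1^e\in\Gamma_K$, the coefficients of $f$ are sums of roots of unity.
\end{Lm}

\begin{proof}
By \ref{Conv}, all open subgroups of $\Gamma_K$ have the same Zariski closure in $\mathrm{GL}(V)$. So $\varphi$ preserves the socle filtration and the isotypic parts of its layers. On a part of type $\kappa^i$, the element $\varphi h$ acts as $q^i\kappa(\gamma_1)^{-i}\varphi$. Under the last hypothesis, $\kappa(\gamma_1)^{-i}\varphi$ has finite order there.
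\end{proof}

\begin{Par}{\bf Characteristic functions.}\label{Char}
Fix $\lambda\in X_\Q/X$ with $n\lambda=0$, and $d\in X(\bD_\G)_\Q$ with $nd\in X$. We call $(q,\theta)$ \emph{admissible} if $\theta\in X(\bD_\G)_\Q$ and $\theta\circ(q\sigma-1)\in d+X$. Then $F^*\cL_\theta=\cL_\theta\otimes\cL_d$ on $\G$ in characteristic $p$.

Let $\cA$ be the set of $A\in\hat\G_\lambda$ for which there is a geometric isomorphism
\[\varphi_A\colon\gamma_1^*\sigma^*A\otimes\cL_d\longrightarrow A.\]
Both sides are canonical models of the same weight, so $\varphi_A$ is defined over $K$ by Proposition~\ref{Can}(a). A power of the operation on the left is the identity on sheaves over $K$. We scale $\varphi_A$ so that the corresponding iterate is the identity. This choice is made once, for all $q$.

For admissible $(q,\theta)$, the $F$-stable members of $\hat\G_{\lambda+\theta}$ are the $A\otimes\cL_\theta$ with $A\in\cA$, and $\varphi_A$ provides each with a Weil structure. Let $\chi_{A,\theta}$ be the characteristic function, multiplied by the power of $\sqrt q$ which makes its norm equal to $1$. The exponent depends only on the weight of $A$. By \cite[25.2]{LuCS}, normalised characteristic functions of all the $F$-stable character sheaves form an orthonormal basis of the class functions on $\G^F$.
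\end{Par}

\begin{Par}{\bf Cuspidal data.}\label{Cusp}
Consider triples $(\bL,w,A_0)$, where $\bL$ is a standard Levi subgroup stable under $\mathrm{ad}(\dot w)\sigma$, and $A_0$ is a cuspidal character sheaf on $\bL$ in a series conjugate to $\lambda$ which satisfies the condition of \ref{Char} for this automorphism and $d$. There are finitely many of them. The complex $\ind_\bL^\G A_0$ is an intersection cohomology extension whose definition involves no parabolic subgroup \cite[4.5]{LuIC}, so it inherits an isomorphism from $\varphi_{A_0}$. By Lusztig \cite[9.2]{LuGreen}, if $q$ exceeds a bound depending only on the root datum, the characteristic function of $\ind_\bL^\G(A_0\otimes\cL_\theta)$ is, up to a fixed sign, the Lusztig induction $R_\bL^\G$ of that of $A_0\otimes\cL_\theta$.

The module $\Hom(A,\ind_\bL^\G A_0)$ is pure and Tate. So Lemma~\ref{Poly} shows that $R_\bL^\G(\chi_{A_0,\theta})$ is a combination of the $\chi_{A,\theta}$ with algebraic coefficients independent of $(q,\theta)$. By \cite[10.4--10.6]{LuCS}, these induced functions span the same space as the $\chi_{A,\theta}$. Solving a constant linear system, we obtain for large $q$
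\begin{equation}\label{Expand}
\chi_{A,\theta}=\sum_{(\bL,w,A_0)}b_{A;\bL,w,A_0}\,R_\bL^\G(\chi_{A_0,\theta}),\tag{$\heartsuit$}
\end{equation}
with algebraic numbers $b_{A;\bL,w,A_0}$ independent of $(q,\theta)$.

By \ref{Horo}(iii), the characteristic functions from any one series span an ideal in the convolution algebra of class functions. Such an ideal is spanned by irreducible characters. It contains the Deligne--Lusztig characters of that series, by the case $\bL=\T$ above. Consequently, the $\chi_{A,\theta}$ ($A\in\cA$) and the geometric Lusztig series $\cE(\G^F,\lambda+\theta)$ are two orthonormal bases of the same space.
\end{Par}

\begin{Lm}\label{Denom}
There is an integer $N\geqslant1$ such that $N\langle\chi_{A,\theta},\rho\rangle$ is integral over $\Z[1/p]$, for all $A\in\cA$, all admissible $(q,\theta)$ with $q$ large, and all $\rho\in\Irr(\G^F)$.
\end{Lm}

\begin{proof}
By \eqref{Expand} and adjunction we may assume that $A$ is cuspidal, since Lusztig restriction preserves virtual characters. Then $A$ is a shifted local system with finite geometric monodromy, extended by zero. At a split point of its support, $\Gamma_K$ normalises the irreducible finite monodromy group and has connected Zariski closure. So it acts by scalars, and thus by a power of $\kappa$. Hence the values of $\chi_{A,\theta}$ are sums of roots of unity times a power of $\sqrt q$.

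Let $\mathbf Z$ be the connected centre. The function $\chi_{A,\theta}$ transforms under $\mathbf Z^F$ by a character. If the inner product is non-zero, $\chi_{A,\theta}\overline\rho$ is therefore $\mathbf Z^F$-invariant. For $g$ in the support, $C_\G^\circ(g)/\mathbf Z$ is unipotent \cite[2.8]{LuIC}. So $|C_{\G^F}(g)|$ is the product of $|\mathbf Z^F|$, a power of $p$ and a bounded integer. The stabiliser in $\mathbf Z^F$ of a conjugacy class lies in $[\G,\G]$, and so has bounded order. Summing over the $\mathbf Z^F$-orbits of classes gives the result.
\end{proof}

\begin{Thm}\label{Const}
For admissible $(q,\theta)$ with $q$ sufficiently large, the matrix
\[\bigl(\langle\chi_{A,\theta},\rho\rangle\bigr)_{A\in\cA,\;\rho\in\cE(\G^F,\lambda+\theta)}\]
is independent of $(q,\theta)$, up to the order of its columns.
\end{Thm}

\begin{proof}
Denote the entries by $M_{A,\rho}$, and put $H_\rho=|\G^F|/\rho(1)$. Let $C_A$ be the operator of convolution with $\chi_{A,\theta}$ on the span of the series. It has the eigenvalue $M_{A,\rho}H_\rho$ on $\rho$.

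We have $(A\otimes\cL_\theta)*(A'\otimes\cL_\theta)=(A*A')\otimes\cL_\theta$. By Proposition~\ref{Can}(c),(d), the multiplicity spaces in the geometric socle layers of the perverse cohomology of $A*A'$ are Tate. By Lemma~\ref{Poly}, the matrix of $C_A$ in the basis $(\chi_{A',\theta})$ is thus the value at $v=\sqrt q$ of a fixed matrix over $\overline\Q[v,v^{-1}]$.

As $(M_{A,\rho})$ is unitary, $\sum_AC_AC_A^\dagger$ has the eigenvalue $H_\rho^2$ on $\rho$; here $\dagger$ denotes the adjoint. Each $H_\rho$ is the value at $q$ of one of finitely many polynomials in $\Q[x]$, by \cite[4.23]{Luchars} and \cite{Ludisc}. By Lagrange interpolation, the operator $\rho\mapsto H_\rho^{-1}\rho$ is therefore given, for large $q$, by a fixed matrix over $\overline\Q(v)$. So there are matrices $B_A(v)$ over $\overline\Q(v)$ such that $B_A(\sqrt q)$ has the eigenvalue $M_{A,\rho}$ on $\rho$. For $A_1,\ldots,A_k\in\cA$, consider
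\[r=\tr(B_{A_1}\cdots B_{A_k})\in\overline\Q(v),\qquad r(\sqrt q)=\sum_\rho M_{A_1,\rho}\cdots M_{A_k,\rho}.\]
These power sums determine the multiset of columns, so it suffices to show that $r$ is constant.

Write $r=r_0+b/c$, where $r_0$ is a Laurent polynomial and $b$, $c$ are polynomials with $\deg b<\deg c$ and $c(0)\neq0$. By Lemma~\ref{Denom}, the numbers $b(\sqrt q)/c(\sqrt q)$ have bounded denominators away from $p$. For large $q$ their denominators at $p$ are bounded too, because $c(\sqrt q)$ has the same valuations as $c(0)$ there. All their conjugates tend to $0$ as $q$ grows. So they vanish for large $q$, and $r=r_0$.

Finally, $\sum_AB_A(v)B_A(v)^\dagger=1$ for infinitely many real $v$. On the real line this is an identity between rational functions, so it holds identically. Hence the entries of the $B_A(v)$, and with them $r(v)$, are bounded for $0<v<\infty$. A Laurent polynomial with this property is constant.
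\end{proof}

\section{Assembling the table}\label{SecTable}

In this section, we prove Theorem~\ref{Main}. We keep the set-up of \ref{Frob}, with $n=|\W|$ if $k_0=\Q$ and $n$ the $p'$-part of $|\W|$ if $k_0=\F_p$. We label the Kummer local systems so that, for $F$-stable $\cL_\theta$, the characteristic function takes the value $\exp(2\pi\mathrm i\langle\theta,(F-1)t\rangle)$ at an $F$-fixed point $t\bmod Y$.

\begin{Par}{\bf Character types.}\label{CharTypes}
Let $\mu\in X_\Q/X$ label a geometric Lusztig series of $\G^F$, so that $\mu\circ qw\sigma=\mu$ for some $w\in\W$. After conjugation, the smallest parabolic subgroup of $\W$ containing the stabiliser $\W_\mu$ is the Weyl group $\W_\bL$ of a standard Levi subgroup. Then $\mathrm{ad}(\dot w)\sigma$ preserves $\bL$. Average a lift of $\mu$ over $\W_\mu$, and pass to $p'$-parts. This gives $\mu=\lambda+\theta$ with $n\lambda=0$ and $\theta\in X(\bD_\bL)_\Q$. The element $d=\theta\circ(qw\sigma-1)$ satisfies $nd\in X$.

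There are finitely many quadruples $(\bL,w,\lambda,d\bmod X)$. For each of them, let $\Theta$ be the domain of all $\theta\in X(\bD_\bL)_\Q$ with $\W_{\lambda+\theta}\subseteq\W_\bL$. For admissible $(q,\theta)$ with $\theta\in\Theta$, the map $R_\bL^\G$ is, up to a fixed sign, a bijection between the series of $\lambda+\theta$ in $\bL^{\dot wF}$ and in $\G^F$ \cite[11.4.3]{DM}.

Let $J$ be the set of pairs consisting of a quadruple and a column of the constant matrix which Theorem~\ref{Const} attaches to it. Each $j\in J$ comes with data $\Theta_j$, $w_j$, $d_j$, and with irreducible characters $\rho_{j,\theta}$ for the parameters $\theta$ of Definition~\ref{Table}. These exhaust $\Irr(\G^F)$. By Theorem~\ref{Const}, \eqref{Expand} and the transitivity of Lusztig induction,
\begin{equation}\label{Rho}
\rho_{j,\theta}=\sum_{(\bL_0,w_0,A_0)}b_{j;\bL_0,w_0,A_0}\,R_{\bL_0}^\G(\chi_{A_0,\theta})\tag{$\diamondsuit$}
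\end{equation}
for large $q$, with constant coefficients. Here $\bL_0\subseteq\bL$, $w_0\in\W_\bL w_j$, and $A_0$ is cuspidal.
\end{Par}

\begin{Par}{\bf Class types.}\label{ClassTypes}
Consider the following closed subgroups of $\T$: the kernels of the roots and, for each standard Levi subgroup $\bL$ and $x,x'\in\W$, the set of $z$ such that $x(z)$ and $x'(z)$ have the same image in $\bD_\bL$. This arrangement partitions $\T$ into finitely many connected strata $Z$, each open in a torsion coset of a subtorus. The centraliser $C_\G(z)$ is the same for all $z\in Z$. Choose a domain in $Y_\Q$ which lifts $Z$. Dividing it by $n$ singles out a component $\tilde Z$ of the preimage of $Z$ under the $n$th power map.

Choose a torsion point $z_0\in Z$. For each unipotent class of $C_\G^\circ(z_0)$, with representative $u$, choose by Theorem~\ref{Split} a split element $g=yz_0uy^{-1}$. Put
\[\iota\colon Z\to\G,\qquad z\mapsto yzuy^{-1}.\]
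For $h\in\Gamma_K$, the element $y^{-1}h(y)$ centralises $z_0$ and hence $Z$. The unipotent part of $g$ is rational, so $\iota$ is defined over $K$. These finitely many families meet every conjugacy class, and this remains so after reduction modulo large primes.

Let $\iota'$ be the conjugate of $\iota$ under the automorphism $\zeta\mapsto\zeta^a$ of $K$. In characteristic $p$ we have $F(\iota(z))=\sigma\iota'(z^q)$. A \emph{class type} $i$ consists of
\begin{enumerate}[label=(\roman*)]
\item a family $\iota$, whose domain in $Y_\Q$ we denote by $Z_i$;
\item an element $w_i\in\W$, and a point $b_i$ taken from a fixed set of representatives for the components of the variety
\[\{b\in\G\mid b\,\sigma\iota'(z)\,b^{-1}=\iota(w_i\sigma(z))\text{ for all }z\};\]
\item an element $c_i\in Y$, taken modulo $nY$, such that the map $\tilde z\mapsto w_i\sigma(\tilde z^q)$, followed by translation by $-c_i/n$, preserves $\tilde Z$.
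\end{enumerate}
The set $I$ of class types is finite and independent of $q$. Let $t\in Z_i$ with $(qw_i\sigma-1)t\in c_i+nY$, and let $z=t\bmod Y$. Then $\iota(z)$ is fixed by $\mathrm{ad}(b_i)F$, and so defines, by Lang's Theorem, a class $g_{i,t}$ of $\G^F$.

Every class of $\G^F$ arises in this way. Indeed, the rational classes in the geometric class of $\iota(z)$ come from the components of the variety of elements conjugating $F(\iota(z))$ to $\iota(z)$. As the centralisers are constant along the strata, any such element lies in the variety (ii) for some $w_i$. A lift $t$ of $z$ then determines $c_i$.
\end{Par}

\begin{Lm}\label{Values}
Let $(\bL,w,A_0)$ be as in \ref{Cusp}, where we only require $d$ and $\theta$ to lie in $X(\bD_\bL)_\Q$. For $i\in I$, there are Laurent polynomials $f_x$ $(x\in\W)$ such that, for large $q$ and all $\theta$ and $t$,
\[R_\bL^\G(\chi_{A_0,\theta})(g_{i,t})=\sum_{x\in\W}f_x(\sqrt q)\exp\bigl(2\pi\mathrm i\,\langle\theta,(qw\sigma-1)x(t)\rangle\bigr).\]
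\end{Lm}

\begin{proof}
We follow Lusztig's character formula \cite[8.5]{LuCS}, keeping track of the Galois action. Let $\bD=\bD_\bL$, let $\bP$ be the standard parabolic subgroup with Levi complement $\bL$, and denote the map $\bP\to\bD$ by a bar. Let $\mathcal K$ be the direct image of the complex induced by $A_0$ under
\[\G\times_\bP\bP\to\G\times\bD,\qquad(h,h')\mapsto(hh'h^{-1},\overline{h'}).\]
Its support is finite over $\G$, and $\mathrm{pr}_{1*}(\mathcal K\otimes\mathrm{pr}_2^*\cL_\theta)=\ind_\bL^\G(A_0\otimes\cL_\theta)$. So $\mathcal K$, like its direct image, is an intersection cohomology extension from an open set on which $\bP$ plays no role, and it inherits an isomorphism from $\varphi_{A_0}$. By \ref{Cusp}, the required value is the sum of the Frobenius traces on the stalks of $\mathcal K\otimes\mathrm{pr}_2^*\cL_\theta$ at the rational points $(\iota(z),\overline{x(z)})$ with $x\in\W$, up to a fixed sign and a fixed power of $\sqrt q$. By the choice of the strata, it depends only on $i$ which $x$ give rational points and which give the same point. We take one $x$ for each rational point, and put $f_x=0$ for all other $x$.

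Fix such an $x$, and pull $\mathcal K$ back to $\tilde Z$ along $\tilde z\mapsto(\iota(\tilde z^n),\overline{x(\tilde z^n)})$. We claim that its cohomology sheaves become geometrically constant. The variety of conjugates $h\bP h^{-1}$ containing $\iota(z)$ does not depend on $z\in Z$. If the image of $h^{-1}\iota(z)h$ in $\bL$ lies in the support of $A_0$, its semisimple part is isolated in $\bL$. Hence, as $z$ varies, this image only changes by elements of the connected centre of $\bL$. Since $A_0$ is equivariant under translation by $n$th powers of such elements \cite[2.18]{LuCS}, the claim follows.

Let $V$ be the fibre of one of these constant sheaves. Evaluating above $z_0$, we see that $V$ is a summand of a stalk of $\ind_\bL^\G A_0$ at a split element. So $V$ is Tate. The pull-back of $\cL_d$ to $\tilde Z$ is canonically trivial, because $nd\in X$. Therefore $\varphi_{A_0}$ and the data $(w_i,b_i,c_i)$ induce an automorphism $\varphi$ of $V$ as in Lemma~\ref{Poly}. It does not depend on $q$, $\theta$ or $t$.

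The vector $x(t)$ specifies a compatible system of roots of $\overline{x(z)}$. It thus trivialises the stalks of $\cL_\theta$ and $\cL_d$ at that point, the latter in the canonical way just used. In these trivialisations, the Frobenius map is $\varphi h$ multiplied by $\exp(2\pi\mathrm i\langle\theta,(qw\sigma-1)x(t)\rangle)$, where $\gamma_1h$ is a Frobenius element for $q$. It remains to apply Lemma~\ref{Poly}.
\end{proof}

\begin{Par}{\bf Proof of Theorem~\ref{Main}.}
Apply Lemma~\ref{Values} to each term of \eqref{Rho}. As $\theta$ is fixed by $\W_\bL$, we may replace $w_0$ by $w_j$ in the exponent. This shows that $\rho_{j,\theta}(g_{i,t})$ has the form \eqref{Entry}. All irreducible characters and all classes occur, and a character table has no repeated rows or columns. So we have a generic table with the required property for all large $q$ as in \ref{Frob}.

Take first $k_0=\Q$. This covers all large powers of all primes outside a finite set. For each prime $p$ in that set, take $k_0=\F_p$. Only finitely many prime powers now remain. Let $m$ be a common multiple of the moduli obtained, of the excluded primes, and of the numbers $pq$ for the remaining prime powers $q=p^r$. If a class modulo $m$ contains a power of an excluded prime $p$, it contains no power of any other prime. Each remaining $q$ is the only prime power in its class, and for it we take the character table of $\G(q)$ itself, with all domains equal to $\{0\}$. This completes the proof.\qed
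\end{Par}

\end{document}
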